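\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Per}{{\rm Per}}

\begin{document}

\title[The sum rule for chaotic billiards]{The Hannay--Ozorio de Almeida sum rule holds for Sinai billiards with infinite horizon\\ and fails for the stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a Sinai billiard on the torus, with no restriction on the horizon, we show that the Liouville measure is the only minimizer of the rate function given by the unstable Jacobian. We use this to prove the sum rule of Hannay and Ozorio de Almeida: closed orbits weighted by their inverse instability equidistribute, and their total weight per unit length tends to $1$. For every Bunimovich stadium we show that the rule is false. There the weight per unit length is asymptotically at least $1+\frac18\log3$ on average.
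\end{abstract}

\section{Introduction}
The closed orbits of a chaotic Hamiltonian flow are believed to sample the energy surface uniformly, once each of them is discounted by its instability. Let $\Phi^t$ be a flow on a three-dimensional energy surface, with normalized Liouville measure $m$. For a primitive closed orbit $\gamma$, write $\ell(\gamma)$ for its period and $P_\gamma$ for its linearized Poincar\'e map. Given $\psi\in C_c(\mathbb R)$ and a continuous observable $f$, put
$$\Theta_t(\psi,f)=\sum_\gamma\sum_{k\geq1}\frac{\psi(k\ell(\gamma)-t)}{|\det(I-P_\gamma^k)|}\int_\gamma f.$$
Terms for which the determinant is zero or undefined are left out. {\it The sum rule} of Hannay and Ozorio de Almeida \cite{HO84} is the assertion that
\begin{equation}\label{rule}
\lim_{t\to\infty}\Theta_t(\psi,f)=\int\psi(s)ds\int f\,dm.
\end{equation}
It is the classical input of Berry's derivation of random matrix statistics from periodic orbits \cite{Ber85}. Rigorous versions are known for uniformly hyperbolic smooth flows, see Parry \cite{Par86} and Pollicott and Sharp \cite{PS11}.

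The standard testing grounds of this theory are the billiards of Sinai \cite{Sin70} and the stadium of Bunimovich \cite{Bun79}. Their sum rules have been studied heuristically and numerically \cite{Dah95,NDC99}, but we have found no published proof or disproof of \eqref{rule} for either family. Zeta functions and trace formulas for dispersing obstacles are treated in \cite{CP22,Kan26}. The thermodynamic formalism for Sinai billiards has been developed by Baladi and Demers \cite{BD20,BD22}, Baladi, Carrand and Demers \cite{BCD24}, and Climenhaga and Day \cite{CD26}; see \cite{DL26} for a survey. These four papers assume that free flights are bounded. This excludes the original example, a single disc in the torus. With unbounded flights the collision map has infinite topological entropy \cite{CT96}, and the flow has non-hyperbolic orbits.

We decide \eqref{rule} for both families. Theorem \ref{sinai} proves it for all Sinai billiards, and Theorem \ref{stadium} disproves it for all stadia.

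The method comes from Takahasi's work on countable Markov shifts \cite{Tak20}. He observed that if $\beta\phi$ is summable for some $\beta<1$, then the potential $\phi$ pays for the entropy which escapes to infinity. The free energy is then upper semi-continuous, the minimizer of the rate function is unique, and weighted periodic points equidistribute. This idea has been developed further for Markov shifts in \cite{IJV26,IRV26}. The shift of a billiard is not Markov, and we have no Gibbs state at our disposal. Nevertheless the idea applies to Sinai billiards, where $\beta\phi$ is summable for $\beta>2/3$. In the stadium the corresponding series diverges at $\beta=1$, and this is what breaks the rule.

\subsection{Billiards and their closed orbits}
{\it A Sinai table} is the complement in $\mathbb R^2/\mathbb Z^2$ of finitely many, and at least one, disjoint closed convex scatterers with $C^3$ boundaries of positive curvature $K$. Its {\it horizon is infinite} if free flights are unbounded. {\it A stadium} is the set of points of $\mathbb R^2$ within distance $1$ of the segment $[-L/2,L/2]\times\{0\}$, where $L>0$. In both cases $\Phi^t$ is the unit speed billiard flow, and observables are continuous functions of position and velocity.

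Let $M$ be the collision space, with arclength $r$ and reflection angle $\varphi\in(-\pi/2,\pi/2)$. Let $T$ be the collision map and $\tau$ the flight time. The map $T$ preserves the probability measure $\mu$ proportional to $\cos\varphi\,drd\varphi$. Unless otherwise stated we use the coordinates $(r,\sin\varphi)$, rescaled so that $\mu$ is the Lebesgue measure.

A point of $M$ is {\it regular} if its flight is nowhere tangent to the boundary and, for the stadium, neither starts nor ends at a junction of an arc and a segment. Write
$$\tau_n=\sum_{j=0}^{n-1}\tau\circ T^j,\qquad\bar\tau=\int\tau d\mu,\qquad D_n(x)=|\det(I-DT^n(x))|.$$
Let $\Per_n$ be the set of $x$ such that all iterates of $x$ are regular, $T^nx=x$ and $D_n(x)\neq0$. With $\hat f(x)=\int_0^{\tau(x)}f(\Phi^sx)ds$ we have
\begin{equation}\label{theta}
\Theta_t(\psi,f)=\sum_{n\geq1}\sum_{x\in\Per_n}\frac{\psi(\tau_n(x)-t)\hat f(x)}{D_n(x)}.
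\end{equation}

\subsection{Uniqueness of minimizer}
Consider a Sinai table. The curvature $\mathcal B$ of the outgoing unstable front is the continued fraction determined by
\begin{equation}\label{front}
\mathcal B\circ T=\frac{2K}{\cos\varphi}\circ T+\frac1{\tau+1/\mathcal B}.
\end{equation}
{\it The geometric potential} is $\phi=-\log(1+\tau\mathcal B)$. It satisfies $\phi\leq-\log\lambda$, where $\lambda=1+2\tau_{\min}K_{\min}>1$. For an invariant probability measure $\nu$ with entropy $h(\nu)$ and $\int\phi d\nu>-\infty$, put
$$I(\nu)=-h(\nu)-\int\phi d\nu.$$
Pesin's formula says that $I(\mu)=0$.

\begin{theorem}\label{unique}
Consider a Sinai table with finite or infinite horizon. Let $\nu\neq\mu$ be a $T$-invariant probability measure on the set of regular points with $\int\phi d\nu>-\infty$. Then $I(\nu)>0$.
\end{theorem}

For finite horizon this is contained in \cite{BD22}. We do not assume that the logarithm of the distance to the singularities is integrable, a property which can fail for invariant measures \cite{CDLZ24}. Let $\delta_x^n$ denote the empirical measure of $x,Tx,\ldots,T^{n-1}x$.

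\begin{cor}\label{decay}
For a Sinai table and any weak*-neighborhood $\mathcal G$ of $\mu$,
$$\varlimsup_{n\to\infty}\frac1n\log\sum_{x\in\Per_n,\ \delta_x^n\notin\mathcal G}\frac1{D_n(x)}<0.$$
\end{cor}

\subsection{The sum rule for Sinai billiards}
Corollary \ref{decay} does not determine the total weight of periodic points. Our main result does.

\begin{theorem}\label{sinai}
For every Sinai table, with finite or infinite horizon, the sum rule \eqref{rule} holds. In particular, for every $b>0$ the primitive closed orbits satisfy
$$\lim_{t\to\infty}\sum_{t\leq\ell(\gamma)\leq t+b}\frac{\ell(\gamma)}{|\det(I-P_\gamma)|}=b.$$
Moreover, for every bounded continuous $u\colon M\to\mathbb R$,
$$\lim_{n\to\infty}\sum_{x\in\Per_n}\frac{u(x)}{D_n(x)}=\int u\,d\mu.$$
\end{theorem}

\subsection{Failure for the stadium}
The vertical orbits between the flat sides of a stadium are called {\it bouncing ball orbits}. They have period $4$ and are degenerate, so they do not enter $\Theta_t$. Let $m_0$ be the uniform probability measure on their union. It is singular with respect to $m$.

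\begin{theorem}\label{stadium}
For every stadium and all $\psi\geq0$, $f\geq0$,
$$\varliminf_{t\to\infty}\left(\Theta_t(\psi,f)-\frac{\log3}2\sum_{k\in\mathbb Z}\psi(4k-t)\int f\,dm_0\right)\geq\int\psi(s)ds\int f\,dm.$$
Hence \eqref{rule} fails, and it fails even on average:
$$\varliminf_{t\to\infty}\frac1t\sum_{k\ell(\gamma)\leq t}\frac{\ell(\gamma)}{|\det(I-P_\gamma^k)|}\geq1+\frac{\log3}8.$$
\end{theorem}

\begin{remark}
The excess is carried by isolated hyperbolic orbits which approach the bouncing ball orbits. Such orbits were studied semiclassically by Tanner \cite{Tan97}. A crossing of the stadium of length $s$ has weight of order $s^{-1}$, which just cancels the factor $\ell(\gamma)$ in the sum. A flight of length $s$ on a Sinai table has weight $O(s^{-3/2})$. Theorem \ref{stadium} is only a lower bound, and we do not claim that its constant is sharp.
\end{remark}

\subsection{Background on billiards}
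We use the following facts, all of which hold without restriction on the horizon. The general reference is \cite{CM06}. The letters $C,c,\kappa$ denote positive constants which may change from line to line.

\begin{itemize}
\item[(B1)] For both families, $T$ and $\Phi^t$ are mixing and $\mu$ has non-zero Lyapunov exponents \cite{Sin70,Bun79,CM06}. For $\alpha>0$ and $\mu$-a.e. $x$ there is $A$ such that, for all $j\in\mathbb Z$, the ball of radius $A^{-1}e^{-\alpha|j|}$ about $T^jx$ consists of regular points, and $T,\tau$ have $C^2$ norm at most $Ae^{\alpha|j|}$ on it \cite{KS86}.
\end{itemize}
The other facts concern Sinai tables.
\begin{itemize}
\item[(B2)] In the coordinates $(r,\varphi)$ the stable and unstable directions are uniformly transverse, and are contracted by $C\lambda^{-k}$ under $DT^k$ and $DT^{-k}$ respectively. Let $\rho(x)$ be the minimum of $\cos\varphi(x)$, $\cos\varphi(Tx)$, $1/\tau(x)$, and the distance from the lifted flight of $x$ to the scatterers other than the two it joins. There is $d_0\geq1$ such that the ball of radius $\kappa\rho(x)^{d_0}$ about $x$ consists of regular points, and $T,\tau$ have $C^2$ norm at most $C\rho(x)^{-d_0}$ on it \cite[Chapters 2, 4]{CM06}.

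\item[(B3)] Consider the segments which join two lifted scatterers, enter the interior of none, and have length in $[s,s+1]$. Modulo $\mathbb Z^2$ they join at most $C$ pairs of scatterers, and $\cos\varphi\leq Cs^{-1/2}$ at their ends. Also $\mu\{\tau>s\}\leq Cs^{-2}$. See \cite{Ble92} and \cite[Chapter 4]{CM06}.

\item[(B4)] Two distinct points which lie in the same component of the domain of smoothness of $T^{-k}$ for all $k$ bound an arc of an unstable manifold. Both $r$ and $\varphi$ are monotone along its backward images, and $T$ expands the length element $\cos\varphi|dr|$ on them by $e^{-\phi}$. {\it The homogeneity strips} are cut out by the lines $\pi/2-|\varphi|=k^{-2}$ with $k$ large. If the arc and each of its backward images lie in one strip, then
$$J(x,y)=\exp\sum_{j\geq1}\left(\phi(T^{-j}y)-\phi(T^{-j}x)\right)$$
is bounded away from $0$ and $\infty$ for $x,y$ in the arc, and almost every point of the arc is forward generic for $\mu$ \cite[Chapters 4--7]{CM06}.
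\end{itemize}

\section{Proofs of the main results}
Theorems \ref{sinai} and \ref{stadium} rest on two one-sided estimates. The first uses only hyperbolicity and mixing. The second needs the uniqueness of minimizer.

\begin{prop}\label{lower}
For a Sinai table or a stadium, and non-negative $\psi,f,u$ as above,
$$\varliminf_{t\to\infty}\Theta_t(\psi,f)\geq\int\psi\int f\,dm,\qquad\varliminf_{n\to\infty}\sum_{\Per_n}\frac u{D_n}\geq\int u\,d\mu.$$
\end{prop}

\begin{prop}\label{upper}
For a Sinai table and $\psi\geq0$,
$$\varlimsup_{t\to\infty}\Theta_t(\psi,1)\leq\int\psi,\qquad\varlimsup_{n\to\infty}\sum_{\Per_n}\frac1{D_n}\leq1.$$
Moreover $\sum_\gamma\sum_{k\geq2}\ell(\gamma)/|\det(I-P_\gamma^k)|<\infty$.
\end{prop}

We first derive the two theorems from these propositions.

\subsection*{Proof of Theorem \ref{sinai}}
By linearity we may take $\psi\geq0$ and $0\leq f\leq1$. Proposition \ref{lower} for $f$ and $1-f$, together with Proposition \ref{upper}, gives \eqref{rule}. The statement on $\Per_n$ follows in the same way. The terms with $k\geq2$ contribute $o(1)$ because their total sum is finite. To obtain the statement on primitive orbits, approximate the indicator function of $[0,b]$ from above and below. \qed

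\subsection*{Proof of Theorem \ref{stadium}}
Fix $\epsilon>0$. Let $N=n_1+n_2$ be large and even, with $\frac14+\epsilon\leq n_1/N\leq\frac34-\epsilon$. We construct a closed orbit which hits each semicircle once, at arclength $s$ from one of its ends. It crosses to the right in $n_1$ flights and returns in $n_2$ flights.

Unfold the reflections in the flat sides. The $i$-th crossing becomes a segment with horizontal and vertical extents
$$X=L+2\sin s,\qquad Y_i=2n_i-2+2\cos s.$$
It makes the angle $\theta_i=\arctan(X/Y_i)$ with the vertical. The normal at either collision point on a semicircle makes the angle $s$ with the vertical. So the law of reflection at both points reads
$$2s=\theta_1+\theta_2.$$
By the intermediate value theorem this equation has a solution $s=O(1/N)$, and then $\theta_i=\frac L{2n_i}(1+O(1/N))$.

All the other reflections of the $i$-th crossing lie on the flat sides if and only if $(1+\cos s)\tan\theta_i>\sin s$, that is, $\theta_i>s/2$. For both $i$ together this means $\frac13<\theta_1/\theta_2<3$, which holds for large $N$. The stadium is convex, and the trajectory closes up because $N$ is even. The left collision can be placed near either end of its semicircle. We thus obtain two primitive closed orbits for each ordered pair $(n_1,n_2)$, and all these orbits are distinct.

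The crossings have lengths $\ell_i=2n_i+O(1/N)$. Put $k=2/\cos(\theta_1-s)$. The map $P_\gamma$ is conjugate to
$$\begin{pmatrix}1&0\\-k&1\end{pmatrix}\begin{pmatrix}1&\ell_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-k&1\end{pmatrix}\begin{pmatrix}1&\ell_1\\0&1\end{pmatrix},$$
whose trace is $2-2k(\ell_1+\ell_2)+k^2\ell_1\ell_2$. Hence
$$|\det(I-P_\gamma)|=16n_1n_2(1+O(1/N)),\qquad\ell(\gamma)=2N+O(1/N).$$
For fixed $N$, the sum of $\ell(\gamma)/|\det(I-P_\gamma)|$ over these orbits is
$$(1+o(1))\sum_{n_1}\frac{2\cdot2N}{16n_1(N-n_1)}=\frac14\int_{1/4+\epsilon}^{3/4-\epsilon}\frac{dv}{v(1-v)}+o(1).$$
The main term tends to $\frac12\log3$ as $\epsilon\to0$. Each crossing is almost vertical and has constant horizontal speed. So the normalized arclength measures of these orbits converge to $m_0$, uniformly in $n_1$.

Write $f=f_1+f_2$ with $f_1,f_2\geq0$ continuous, $f_2=f$ on the bouncing ball orbits, and $\int f_2dm<\epsilon$. Bound $\Theta_t(\psi,f_1)$ from below by Proposition \ref{lower}, and $\Theta_t(\psi,f_2)$ by the orbits just constructed. Since $2N$ runs over the large multiples of $4$, letting $\epsilon\to0$ gives the first assertion. The second follows by taking $f=1$ and integrating in $t$. \qed

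\subsection{Closing orbit segments}
We compare periodic points with almost periodic ones, in the manner of Margulis \cite{Mar04}. The tool is a version of Katok's closing lemma \cite{Kat80} which keeps track of $D_n$.

Fix $\chi>0$ smaller than the positive Lyapunov exponent of $\mu$, and for a Sinai table also smaller than $\log\lambda$. Put $\alpha=\chi/8$. For $A\geq1$ and $0\leq j\leq n$ write
$$\langle j\rangle=\min\{j,n-j\},\qquad w_j=e^{-\chi\langle j\rangle/2},\qquad A_j=Ae^{\alpha\langle j\rangle}.$$
We call $x$ {\it $(n,A)$-good} if the points $x_j=T^jx$ satisfy the following:
\begin{itemize}
\item[(G1)] the ball of radius $1/A_j$ about $x_j$ consists of regular points, and $T,\tau$ have $C^2$ norm at most $A_j$ on it;
\item[(G2)] there is an invariant splitting $E^s_j\oplus E^u_j$ along $x_0,\ldots,x_n$ whose projections satisfy $\|DT^k\Pi_j^s\|\leq A_je^{-\chi k}$ for $0\leq k\leq n-j$, and $\|DT^{-k}\Pi^u_j\|\leq A_je^{-\chi k}$ for $0\leq k\leq j$;
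\item[(G3)] the angle between $E_0^s$ and $E^u_n$ is at least $1/A$.
\end{itemize}

\begin{lemma}\label{closing}
For each $A$ there are $C_A,n_A,\eta_A>0$ with the following property. Let $n\geq n_A$ and $|z|,|z'|\leq\eta\leq\eta_A$. There is an injection $x\mapsto y$ from the $(n,A)$-good solutions of $T^nx-x=z$ to the solutions of $T^ny-y=z'$, such that $y,\ldots,T^{n-1}y$ are regular, $D_n(x)D_n(y)\neq0$, and
$$|y-x|+|\tau_n(y)-\tau_n(x)|+\left|\log\frac{D_n(y)}{D_n(x)}\right|\leq C_A\eta.$$
\end{lemma}
\begin{proof}
Writing $T^jy=x_j+\zeta_j$, we must solve
$$\zeta_{j+1}=T(x_j+\zeta_j)-x_{j+1}\quad(0\leq j<n),\qquad\zeta_n-\zeta_0=z'-z.$$
The linear part is the operator $\mathcal L\zeta=b$ with $b_j=\zeta_{j+1}-DT(x_j)\zeta_j$ for $j<n$ and $b_n=\zeta_n-\zeta_0$. We use the norms
$$\|\zeta\|=\max_j|\zeta_j|/w_j,\qquad\|b\|'=\max\left\{|b_n|,\ \max_{j<n}A_j|b_j|/w_j\right\}.$$
The first $n$ linear equations are solved by
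$$\zeta_j=\sum_{i<j}DT^{j-i-1}\Pi^s_{i+1}b_i-\sum_{j\leq i<n}DT^{j-i-1}\Pi^u_{i+1}b_i,$$
and (G2) gives $\|\zeta\|\leq C\|b\|'$. Adding $DT^jv^s+DT^{j-n}v^u$ with $v^s\in E_0^s$ and $v^u\in E^u_n$ changes $\zeta_n-\zeta_0$ by $v^u-v^s+O(Ae^{-\chi n}(|v^s|+|v^u|))$. By (G3), for large $n$ the operator $\mathcal L$ is therefore invertible, and $\|\mathcal L^{-1}\|$ is bounded in terms of $A$.

On the ball $\|\zeta\|\leq s\leq1/A$, the derivative of the $j$-th equation differs from its value at $0$ by an operator of rank at most $2$ and norm at most
$$sA_j^2w_j=sA^2e^{-\chi\langle j\rangle/4}.$$
The contraction principle gives a solution with $\|\zeta\|\leq C_A\eta$, which is unique in a ball of radius depending only on $A$. If two good points $x,x'$ lead to the same $y$, then the orbit of $x'$ solves the system at $x$ with $z'=z$, and has norm at most $2C_A\eta$. So $x'=x$ for small $\eta$.

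By (G1), $|\tau_n(y)-\tau_n(x)|\leq\sum_jA_j|\zeta_j|$, which is $O(\eta)$. Finally $|\det\mathcal L|=D_n(x)$, and the derivative of the system at $\zeta$ has determinant $\pm D_n(y)$. We pass from one to the other by adding the operators of rank at most $2$ one at a time. The inverses stay bounded, and each step multiplies the determinant by $1+O(\eta e^{-\chi\langle j\rangle/4})$. This proves the last estimate.
\end{proof}

Let $g_\eta$ be a continuous probability density on $\mathbb R^2$ supported in $|z|\leq\eta$. For $u\geq0$ vanishing where $D_n=0$, the area formula gives
\begin{equation}\label{area}
\int u(y)g_\eta(T^ny-y)d\mu(y)=\int g_\eta(z)\sum_{y\colon T^ny-y=z}\frac{u(y)}{D_n(y)}\,dz.
\end{equation}

\begin{lemma}\label{mix}
Let $u,v$ be bounded measurable functions which vanish outside $\{\tau\geq s_0\}$ for some $s_0>0$. Put $\Lambda=\iint u(y)v(y')g_\eta(y'-y)d\mu d\mu$ and $W_n(y)=u(y)v(T^ny)g_\eta(T^ny-y)$. Then
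$$\lim_{n\to\infty}\int W_nd\mu=\Lambda,\qquad\lim_{t\to\infty}\sum_{n\geq1}\int\psi(\tau_n-t)W_nd\mu=\frac\Lambda{\bar\tau}\int\psi.$$
\end{lemma}
\begin{proof}
The continuous kernel is a uniform limit of finite sums of products, so we may replace it by $1$. The first limit is then the mixing of $T$. For the second, extend $u$ and $v$ to the flow boxes of height $s_1\leq s_0$. The correlation of these extensions at a large time $t$ equals
$$\frac1{\bar\tau}\sum_n\int\max\{s_1-|\tau_n-t|,0\}\,u\cdot v\circ T^nd\mu.$$
It tends to $(s_1/\bar\tau)^2\int u\int v$ because the flow is mixing. This is the claim for a tent function $\psi$. Combinations of translated tents give all $\psi\in C_c(\mathbb R)$ by uniform approximation on a fixed interval.
\end{proof}

\subsection*{Proof of Proposition \ref{lower}}
By (B1) and the theorems of Oseledets and Lusin, there are compact sets $P$ of measure arbitrarily close to $1$ with the following properties. The Oseledets splitting is continuous on $P$. For some $A$ and all $y\in P$, $j\in\mathbb Z$, the bounds in (G1) and (G2) hold at $T^jy$ with the constant $Ae^{\alpha|j|}$. Enlarging $A$, we see that $y$ is $(n,A)$-good whenever $y$ and $T^ny$ are in $P$ and close enough.

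Let $\psi_-$ and $\hat f_-$ be the infima of $\psi$ and $\hat f$ over balls of radius $C_A\eta$. For $|z|\leq\eta$ and $n\geq n_A$, Lemma \ref{closing} injects the solutions of $T^ny-y=z$ in $P\cap T^{-n}P$ into $\Per_n$. Integrating against $g_\eta(z)dz$ and using \eqref{theta} and \eqref{area},
$$\Theta_t(\psi,f)\geq e^{-C_A\eta}\sum_{n\geq n_A}\int_{P\cap T^{-n}P}\psi_-(\tau_n(y)-t)\hat f_-(y)g_\eta(T^ny-y)d\mu(y).$$
The terms with $n<n_A$ would vanish for large $t$. Apply Lemma \ref{mix} and then let $\eta\to0$. This gives $\varliminf\Theta_t(\psi,f)\geq\bar\tau^{-1}\int\psi\int_P\hat fd\mu$. Now let $\mu(P)\to1$, and use $\int\hat fd\mu=\bar\tau\int fdm$. The proof for $T$ is the same, with the first limit of Lemma \ref{mix}. \qed

\subsection{Coding by a countable alphabet}
From here on the table is a Sinai table, lifted to the plane. Let $\mathbf n(q)$ be the unit normal pointing out of a scatterer at $q$. {\it A path} is a sequence $(q_j,e_j)_{j\in\mathbb Z}$ of boundary points and unit vectors such that
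$$q_{j+1}=q_j+t_je_j,\qquad e_j-e_{j-1}=2c_j\mathbf n(q_j),\qquad c_j=\langle e_j,\mathbf n(q_j)\rangle\geq0,$$
where $t_j>0$ and the segment $[q_j,q_{j+1}]$ enters the interior of no scatterer. Tangencies are allowed, both at vertices and inside segments.

Cut the boundaries periodically into closed arcs of length at most a small constant $\delta_0$. {\it A letter} is a pair of arcs, modulo $\mathbb Z^2$, which contain $q_0$ and $q_1$ for some path. Let $\mathcal A$ be the set of letters, and let $|a|$ be $1$ plus the distance between the two arcs of $a$. Let $\Sigma\subset\mathcal A^{\mathbb Z}$ be the set of sequences realized by paths, and $\sigma$ the left shift. Limits of paths are paths, so $\Sigma$ is closed.

Paths with common letters are always translated so that the corresponding vertices lie on the same arcs. For two paths put $d_j=|q_j-q_j'|+|e_j-e_j'|$. The next lemma is a finite form of the monotonicity of the quadratic form commonly used for dispersing fronts.

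\begin{lemma}\label{paths}
There is $\theta\in(0,1)$ such that the following holds for any two paths with the same letters at the times $-k,\ldots,0$.
\begin{itemize}
\item[(a)] If their letters also agree at the times $1,\ldots,k$, then $d_0\leq C\theta^k$.
\item[(b)] If $[q_0,q_1]$ and $[q_0',q_1']$ pass within distance $\varepsilon$ of a third scatterer, on the same side of it, then $d_0\leq C(\theta^k+\varepsilon^{1/3})$.
\item[(c)] $d_1\leq Ct_0c_1^{-2}d_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\Delta_j=q_j-q_j'$, $E_j=e_j-e_j'$, and
$$Q_j=\langle E_j,\Delta_j\rangle,\qquad G_j=|E_j|^2+(c_j+c_j')|\Delta_j|^2.$$
While the letters agree we have $d_j\leq C\delta_0$. The law of reflection and the positivity of the curvature give
\begin{equation}\label{mono}
\begin{split}
Q_{j+1}-Q_j&=\tfrac12(t_j+t_j')|E_j|^2+\langle E_{j+1}-E_j,\Delta_{j+1}\rangle\\
&\geq\tfrac12(t_j+t_j')|E_j|^2+\kappa(c_{j+1}+c'_{j+1})|\Delta_{j+1}|^2.
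\end{split}
\end{equation}
In particular $G_j\leq C(Q_{j+1}-Q_{j-1})$.

We claim that $|\Delta_j|\leq C(c_j+c_j'+|E_j|)$. This is trivial if $c_j\geq1/2$. Otherwise $|\langle e_j,\mathbf n(q_j)-\mathbf n(q_j')\rangle|\geq\kappa|\Delta_j|$, and the left side is at most $c_j+c_j'+|E_j|$. Next, $E_j$ is normal to $e_j$ and $\Delta_j$ is tangent to the boundary at $q_j$, up to angles $O(d_j)$. Hence $|Q_j|\leq|E_j||\Delta_j|(c_j+Cd_j)$. These two bounds imply
\begin{equation}\label{gain}
|Q_j|+d_j^3\leq CG_j\leq C(Q_{j+1}-Q_{j-1}).
\end{equation}
Thus a positive $Q_j$ grows exponentially in forward time, and a negative one in backward time. As $Q_j$ is bounded, agreement in the past gives $Q_{-1}\geq-C\theta^{3k}$ for a suitable $\theta$. Agreement in the future gives $Q_1\leq C\theta^{3k}$. Now (a) follows from \eqref{gain}.

For (b) we may assume $\varepsilon<\tau_{\min}/2$. Let $b=q_0+se_0$ and $b'=q_0'+s'e_0'$ be the points closest to the third scatterer. They are at distance at least $\tau_{\min}/2$ from the ends of their segments. They lie within $\varepsilon$ of the points of the scatterer where the tangent is parallel to $e_0$ and $e_0'$. The chord between the latter points has length $O(|E_0|)$ and makes an angle $O(|E_0|)$ with $e_0$. Therefore
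\begin{equation}\label{flyby}
Q_0+\tfrac12(s+s')|E_0|^2=\langle E_0,b-b'\rangle=O(|E_0|^3+\varepsilon).
\end{equation}
For small $\delta_0$ this gives $Q_0+\kappa|E_0|^2\leq C\varepsilon$. Together with \eqref{mono} and the bound on $Q_{-1}$, we obtain $G_0\leq C(\theta^{3k}+\varepsilon)$. This proves (b).

For (c), the line of the second flight passes within $\varepsilon=Ct_0d_0$ of $q_1$. If $\varepsilon\leq\kappa c_1^2$, then by transversality it enters the scatterer within $C\varepsilon/c_1$ of $q_1$, and the entry point is $q_1'$. Otherwise the bound on $|\Delta_1|$ is trivial. Finally $|E_1|\leq C(|E_0|+|\Delta_1|)$.
\end{proof}

By (a), each $\omega\in\Sigma$ determines its path, and $\pi(\omega)=(q_0,e_0)$ modulo $\mathbb Z^2$ depends continuously on $\omega$. In particular there are only countably many periodic paths. We move the ends of the arcs slightly, so that none is a vertex of a periodic path. Each point of $\Per_n$ then has a unique code, and is determined by $n$ consecutive letters. We regard $\mu$ as a measure on $\Sigma$, and $\rho$ as a function on $\Sigma$.

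The continued fraction \eqref{front} converges uniformly on $\Sigma$. So $\phi$ extends to a continuous function $\Sigma\to[-\infty,-\log\lambda]$. By (B3),
\begin{equation}\label{summable}
e^{\phi(\omega)}\leq Cc_0/t_0\leq C|\omega_0|^{-3/2},\qquad\#\{a\in\mathcal A\colon s\leq|a|\leq s+1\}\leq C.
\end{equation}
Hence $\sum_a\sup_{[a]}e^{\beta\phi}<\infty$ for $\beta>2/3$. This is the summability condition of \cite{Tak20}.

\subsection*{Proof of Theorem \ref{unique}}
We prove more: $I(\nu)>0$ for every shift-invariant probability measure $\nu\neq\mu$ on $\Sigma$ with $\int\phi d\nu>-\infty$. By \eqref{summable}, the partition into letters has finite entropy. By ergodic decomposition we may assume that $\nu$ is ergodic. We may also assume $h(\nu)>0$.
\medskip

\noindent{\it Step 1: almost every path is regular.}
Vertices with $c_j=0$ have $\phi=-\infty$, so they almost surely do not occur. Call the time $j$ {\it special} if $q_j$ is the end of an arc, or if $[q_j,q_{j+1}]$ touches a third scatterer. Suppose two paths have a special event of the same kind at time $j$: the same end of an arc, or the same side of the same scatterer. If they have the same letter at $j$, then $Q_j\leq0\leq Q_{j+1}$, by \eqref{mono} and by \eqref{flyby} with $\varepsilon=0$.

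If this happens at two times $i$ and $j\geq i+3$, and the letters in between agree, then $Q_{i+1}=Q_{i+3}=0$. So $d_{i+2}=0$ by \eqref{gain}. Thus only countably many paths with transverse vertices have infinitely many special times. If special times had positive probability, then by recurrence $\nu$ would be carried by the codes of one periodic path. That path has a unique code up to the shift, which contradicts $h(\nu)>0$. We may therefore regard $\nu$ as a $T$-invariant measure on regular points.
\medskip

\noindent{\it Step 2: the past determines an unstable arc.}
Let $\xi$ be the partition of the regular points $x$ according to the letter of the flight from $x$ and the homogeneity strip of $Tx$. Here arcs and strips are taken half-open. Since $\log\tau$ and $\log\cos\varphi$ are $\nu$-integrable, $\xi$ has finite entropy. It is a generator by Lemma \ref{paths}(a). Put
$$W(x)=\{y\colon T^{-j}y\in\xi(T^{-j}x)\text{ for all }j\geq1\}.$$

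Let $x$ be backward recurrent and $y\in W(x)$. By \eqref{gain}, the two backward paths satisfy $Q_{-k}\geq0$ and $d_{-k}\to0$. Choose a large $k$ for which $c_{-k}$ is much larger than $d_{-k}$. Then $Q_{-k}\geq0$ means that linear interpolation of base points and directions joins $T^{-k}x$ to $T^{-k}y$ by a diverging front.

The rays of a diverging front lie between its two extreme rays. These have the same letter, and no scatterer fits between them if $\delta_0$ is small. So all the rays are regular, and they reflect into a diverging front. By induction the front is not cut up to time $0$. As $k$ is arbitrarily large, (B4) shows that $x$ and $y$ bound an unstable arc. By monotonicity this arc lies in $W(x)$.

Thus $W(x)$ is a point or an arc to which (B4) applies. If $W(x)$ is a point, then so is $W(Tx)$. By ergodicity and $h(\nu)>0$, the set $W(x)$ is an arc almost surely.
\medskip

\noindent{\it Step 3: comparison with length.}
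We follow the argument of Ledrappier \cite{Led84}. Let $L(x)\in(0,\infty)$ be the integral of $J(x,y)\cos\varphi|dr|$ over $y\in W(x)$, and let $m_x$ be the corresponding probability measure on $W(x)$. Since $T(W(x)\cap\xi(x))=W(Tx)$, a change of variables gives
$$0\leq-\log m_x(\xi(x))=-\phi(x)-\log\frac{L(Tx)}{L(x)}.$$
The coboundary $\log(L\circ T/L)$ is bounded above by an integrable function, so its integral is zero. Let $\nu_x$ be the conditional measure of $\nu$ on $W(x)$. By Jensen's inequality,
$$h(\nu)=-\int\log\nu_x(\xi(x))d\nu\leq-\int\log m_x(\xi(x))d\nu=-\int\phi d\nu.$$

Equality forces $\nu_x$ and $m_x$ to agree on $\xi$ almost surely. By iteration they agree on all future cylinders, so $\nu_x=m_x$. Then $m_x$-almost every point is forward generic for $\nu$, and also for $\mu$ by (B4). Hence $\nu=\mu$. \qed

\subsection{Large deviations}
Write $S_k\phi=\sum_{j<k}\phi\circ\sigma^j$, where the sum starts at $j=0$. For $Y\subset\Sigma$ put
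$$Z_k(Y)=\sum_{w\in\mathcal A^k}\sup_{Y\cap[w]}e^{S_k\phi},$$
where empty cylinders contribute zero. Clearly
\begin{equation}\label{sub}
Z_{k+l}(Y\cap\sigma^{-k}Y')\leq Z_k(Y)Z_l(Y').
\end{equation}
At $x\in\Per_n$, the expanding eigenvalue of $DT^n$ has modulus $e^{-S_n\phi(x)}\geq\lambda^n$. Hence
\begin{equation}\label{perz}
\sum_{x\in Y\cap\Per_n}\frac1{D_n(x)}\leq CZ_n(Y).
\end{equation}

The next proposition is where Takahasi's semi-continuity enters. We combine it with Misiurewicz's construction of invariant measures \cite{Mis76}, and express it through relative entropy.

\begin{prop}\label{ldp}
We have $Z_k(\Sigma)\leq e^{o(k)}$. For every bounded upper semi-continuous $u\colon\Sigma\to\mathbb R$ and every $\epsilon>0$,
$$\varlimsup_{k\to\infty}\frac1k\log Z_k\left(\left\{S_ku\geq k\left(\textstyle\int u\,d\mu+\epsilon\right)\right\}\right)<0.$$
\end{prop}
\begin{proof}
Let $Y_k\subset\Sigma$, and suppose that $\frac1k\log Z_k(Y_k)\to P\geq0$ along a subsequence. Choose a finite subset of $Y_k$, with at most one point in each $k$-cylinder, on which the sum $\Xi_k$ of $e^{S_k\phi}$ is at least $Z_k(Y_k)/2$. Let $\nu_k$ be the probability measure on this subset proportional to $e^{S_k\phi}$. Put $\bar\nu_k=\frac1k\sum_{j<k}\sigma^j_*\nu_k$.

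Let $p$ be the probability vector on $\mathcal A$ proportional to $|a|^{-5/4}$. By \eqref{summable}, the function
$$\tilde\phi(\omega)=\phi(\omega)-\log p(\omega_0)\leq C-\tfrac14\log|\omega_0|$$
is upper semi-continuous and bounded above. Let $R_l(\nu)\geq0$ be the relative entropy of the law of $(\omega_0,\ldots,\omega_{l-1})$ under $\nu$ with respect to $p^{\otimes l}$. Then
\begin{equation}\label{free}
\frac1k\log\Xi_k=-\frac1kR_k(\nu_k)+\int\tilde\phi\,d\bar\nu_k.
\end{equation}
Hence $\int\log|\omega_0|d\bar\nu_k$ is bounded, and $(\bar\nu_k)$ is tight. Let $\nu$ be a limit point. It is a shift-invariant probability measure on $\Sigma$.

Relative entropy with respect to a product measure is superadditive over disjoint blocks, and it is convex. So for fixed $l$,
$$R_k(\nu_k)\geq\frac1l\sum_{j=0}^{k-l}R_l(\sigma^j_*\nu_k)\geq\frac{k-l+1}lR_l\left(\frac1{k-l+1}\sum_{j=0}^{k-l}\sigma^j_*\nu_k\right).$$
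Since $R_l$ is lower semi-continuous, \eqref{free} yields
$$P\leq-\frac1lR_l(\nu)+\int\tilde\phi\,d\nu.$$
In particular $\log|\omega_0|$ and $\phi$ are $\nu$-integrable. As $l\to\infty$, the right side tends to $h(\nu)+\int\phi d\nu=-I(\nu)$. By the form of Theorem \ref{unique} proved above, $P=0$ and $\nu=\mu$.

The choice $Y_k=\Sigma$ gives the first assertion. For the sets in the second assertion we would have $\int u\,d\nu\geq\int u\,d\mu+\epsilon$, which is impossible.
\end{proof}

\subsection*{Proof of Corollary \ref{decay}}
The complement of $\mathcal G$ is covered by finitely many sets $\{\nu\colon\int u\,d\nu\geq\int u\,d\mu+\epsilon\}$, with $u$ bounded and continuous on $M$. Give $u\circ\pi$ the value $\sup u$ where $c_0=0$. Then apply Proposition \ref{ldp} and \eqref{perz}. \qed

\subsection{Recurrence to the singularities}
A periodic orbit whose empirical measure is close to $\mu$ may still pass so near a tangency that Lemma \ref{closing} does not apply. A near miss costs nothing in the weight $1/D_n$. We show that it costs entropy, because it ties the future to the past. A similar mechanism was used by Buzzi \cite{Buz09} for piecewise affine maps.

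\begin{lemma}\label{small}
There is $B>0$ such that $Z_l(Y)\leq Ce^{-cl}$ for all $l\geq1$ and all $Y\subset\Sigma$ with ${\rm diam}\,\pi(Y)\leq e^{-Bl}$.
\end{lemma}
\begin{proof}
Since $\frac34\phi$ is summable, $Z_l(\{S_l\phi<-B_1l\})\leq e^{-l}$ for a large constant $B_1$. Let $\epsilon>0$ be small. Let $U_\delta$ be the closure of the set of $\omega$ for which some $\omega'\in\Sigma$ with $\omega_0'\neq\omega_0$ has $\pi(\omega')$ within $\delta$ of $\pi(\omega)$. A regular flight which avoids the ends of the arcs is outside $U_\delta$ for small $\delta$. So we can fix $\delta$ with $\mu(U_\delta)<\epsilon$. By Proposition \ref{ldp}, the sequences which visit $U_\delta$ at least $\epsilon l$ times in $[0,l)$ contribute at most $Ce^{-cl}$.

Let $\omega,\omega'\in Y$ belong to neither of these two exceptional sets. Suppose they visit $U_\delta$ at the same set of times $V\subset[0,l)$, and have the same letters at those times. If their letters agree before some time $j<l$, then Lemma \ref{paths}(c) and \eqref{summable} give
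$$d_j\leq C^le^{-2S_l\phi(\omega)}d_0\leq C^le^{2B_1l}e^{-Bl}\leq\delta,$$
provided $B$ is large. So their letters agree at time $j$ as well, whether or not $j\in V$. Thus $V$ and the letters on $V$ determine the whole word. These words contribute at most
$$\sum_{\#V<\epsilon l}Z_1(\Sigma)^{\#V}\lambda^{-(l-\#V)},$$
which is exponentially small if $\epsilon$ is small.
\end{proof}

\begin{lemma}\label{window}
There is $c_*>0$ such that $Z_{2k+1}(\sigma^{-k}\{\rho\leq e^{-k}\})\leq Ce^{-c_*k}$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Let $\epsilon>0$ be small and $k$ large. The summability of $\frac34\phi$ gives $Z_1(\{\phi\leq-\epsilon k\})\leq Ce^{-\epsilon k/4}$. By \eqref{sub} and Proposition \ref{ldp}, the sequences with $\min\{\phi,\phi\circ\sigma\}\leq-\epsilon k$ at the center of the window contribute at most $e^{-\epsilon k/4+o(k)}$.

For the other sequences, \eqref{summable} shows that $|\omega_0|$, $1/c_0$ and $1/c_1$ are at most $Ce^{\epsilon k}$. So the central flight passes within $e^{-k}$ of a third scatterer. Fix $\omega_{-k},\ldots,\omega_{-1}$. There are at most $Ce^{2\epsilon k}$ choices of $\omega_0$, the scatterer and the side. For each choice, Lemma \ref{paths}(b) confines $\pi(\omega)$ to a set of diameter at most $e^{-Bl}$, with $l=\lfloor\kappa k\rfloor$.

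Apply Lemma \ref{small} to the letters $\omega_0,\ldots,\omega_{l-1}$. Apply Proposition \ref{ldp} to the letters before and after them. The total is at most $e^{(2\epsilon-c\kappa)k+o(k)}$. Since $c$ and $\kappa$ do not depend on $\epsilon$, the lemma follows.
\end{proof}

\begin{prop}\label{most}
For every $\epsilon>0$ there is $A$ with the following property. Let $\mathcal E_n$ be the set of $x\in\Per_n$ such that more than $\epsilon n$ of the points $T^ix$, $0\leq i<n$, are not $(n,A)$-good. Then $\sum_{\mathcal E_n}1/D_n\leq Ce^{-cn}$.
\end{prop}
\begin{proof}
Put $\alpha'=\min\{1,\alpha/d_0\}$, with $d_0$ from (B2), and let $k_0$ be large. Suppose $x\in\Per_n$ satisfies $\rho(T^jx)\geq e^{-k_0-\alpha'|j|}$ for all $j\in\mathbb Z$. Then (B2) shows that $x$ is $(n,A)$-good for some $A=A(k_0)$. Here the change of coordinates from $(r,\varphi)$ costs only a factor $C/\cos\varphi(T^jx)$ in (G2) and (G3).

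Let $n>2k_0$ and $x\in\mathcal E_n$. For $j\in\mathbb Z/n\mathbb Z$ put
$$k_j=\min\left\{\lfloor-\log\rho(T^jx)\rfloor,\ \lfloor(n-1)/2\rfloor\right\}.$$
Each $i$ for which $T^ix$ is not good lies within $(k_j+1)/\alpha'$ of some $j$ with $k_j\geq k_0$. From the windows $[j-k_j,j+k_j]$ with $k_j\geq k_0$, select disjoint ones greedily in order of decreasing length. Each such $i$ then lies within $4k_j/\alpha'$ of the center $j$ of a selected window. So the selected windows satisfy
$$\sum k_j\geq\alpha'\epsilon n/9.$$

At the cost of a factor $n$, we may assume that a selected window starts at time $0$. Let $\delta>0$, and choose $C_\delta$ with $Z_k(\Sigma)\leq C_\delta e^{\delta k}$ for all $k$. Apply Lemma \ref{window} to the windows, and this bound to the gaps between them. By \eqref{sub} and \eqref{perz}, a given family of windows contributes at most
$$Ce^{\delta n}\prod_jCC_\delta e^{-c_*k_j}\leq Ce^{\delta n-c_*\alpha'\epsilon n/18}\prod_jCC_\delta e^{-c_*k_j/2}.$$
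The sum of the last product over all families is at most
$$\Big(1+\sum_{k\geq k_0}CC_\delta e^{-c_*k/2}\Big)^n.$$
Take $\delta=c_*\alpha'\epsilon/72$, and then take $k_0$ so large that this is at most $e^{\delta n}$.
\end{proof}

\subsection*{Proof of Proposition \ref{upper}}
Let $\epsilon\in(0,1)$, and take $A$ and $c$ from Proposition \ref{most}. Suppose $\psi$ is supported in $[-b,b]$, and let $\psi_+$ be its supremum over balls of radius $C_A\eta\leq1$.

The functions $\tau_n$ and $D_n$ are constant along each orbit in $\Per_n$. So a sum over $\Per_n\setminus\mathcal E_n$ of a non-negative function of $\tau_n$ and $D_n$ is at most $(1-\epsilon)^{-1}$ times the sum over the good points. Apply Lemma \ref{closing} with $z=0$, and integrate in $z'$ using \eqref{area}. For $n\geq n_A$ this gives
\begin{equation}\label{compare}
\sum_{\Per_n}\frac{\psi(\tau_n-t)}{D_n}\leq\frac{e^{C_A\eta}}{1-\epsilon}\int\psi_+(\tau_n(y)-t)g_\eta(T^ny-y)d\mu(y)+Ce^{-cn}.
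\end{equation}
The same holds with $\psi$ and $\psi_+$ replaced by $1$. Lemma \ref{mix} then gives $\varlimsup\sum_{\Per_n}1/D_n\leq e^{C_A\eta}/(1-\epsilon)$. Letting $\eta\to0$ and then $\epsilon\to0$ proves the assertion for $T$.

For the flow, averaging \eqref{theta} along orbits gives
$$\Theta_t(\psi,1)\leq\sum_{n\geq1}\frac{t+b}n\sum_{\Per_n}\frac{\psi(\tau_n-t)}{D_n}.$$
We divide the sum into three ranges of $n$.
\medskip

\noindent{\it Case 1: $n\leq(2/c)\log t$.}
If $|\tau_n(x)-t|\leq b$ and $t$ is large, then some letter $a$ of $x$ has $|a|\geq t/(2n)$. Once its position and the other $n-1$ letters are given, $|a|$ is determined up to $O(n)$. So \eqref{summable} leaves $O(n)$ choices for $a$, each of weight $O((n/t)^{3/2})$. By Proposition \ref{ldp}, $Z_{n-1}(\Sigma)\leq t^{o(1)}$ in this range. The total contribution is at most $t\cdot t^{-3/2+o(1)}$, which tends to zero.
\medskip

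In the other two ranges we use \eqref{compare}. Its error terms add up to $O(t\cdot t^{-2})$.
\medskip

\noindent{\it Case 2: $(2/c)\log t<n<(1-\epsilon)t/\bar\tau$.}
Put $\tau^*=\sup_n\tau_n/n$. By (B3) we have $\tau\in L^{3/2}(\mu)$, so $\tau^*$ is integrable by the maximal ergodic theorem. For each $y$, boundedly many $n$ have $\psi_+(\tau_n(y)-t)\neq0$, and these satisfy $(t+b)/n\leq2\tau^*(y)$ for large $t$. By Birkhoff's theorem, for almost every $y$ none of them is in the present range once $t$ is large. For fixed $\eta$, dominated convergence shows that the contribution tends to zero.
\medskip

\noindent{\it Case 3: $n\geq(1-\epsilon)t/\bar\tau$.}
Here $(t+b)/n\leq(\bar\tau+o(1))/(1-\epsilon)$. By Lemma \ref{mix}, the contribution is at most
$$\frac{e^{C_A\eta}}{(1-\epsilon)^2}\int\psi_++o(1).$$

Letting $t\to\infty$, then $\eta\to0$, and then $\epsilon\to0$ gives $\varlimsup\Theta_t(\psi,1)\leq\int\psi$.

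It remains to treat the repeated orbits. For $x\in\Per_n$, \eqref{summable} gives $\tau_n(x)e^{S_n\phi(x)}\leq Cn\lambda^{-n}$. Hence
$$\sum_\gamma\sum_{k\geq2}\frac{\ell(\gamma)}{|\det(I-P_\gamma^k)|}\leq C\sum_n\sum_{\Per_n}\tau_ne^{2S_n\phi}\leq C\sum_nn\lambda^{-n}Z_n(\Sigma),$$
and this is finite by Proposition \ref{ldp}. \qed

\end{document}
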